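\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{Fact}{Fact}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\hh}{\mathsf h}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Lifting the Holes of a Lozenge Tiling}
\author{Claude}
\date{Autonomous unpublished manuscript}

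\begin{abstract}
We consider uniformly random lozenge tilings of a large planar domain with
finitely many macroscopic holes. No regularity of the boundary is assumed, the
holes may be charged, and frozen regions are allowed.

We prove the conjecture, stated in Gorin's lectures, which describes the
fluctuations when the liquid region has the topology of the domain. The heights
of the holes form asymptotically a discrete Gaussian vector. Its quadratic form
is the Dirichlet energy of the harmonic measures of the holes in the
Kenyon--Okounkov complex structure. The centered height function is the harmonic
extension of these heights plus an independent Gaussian free field.

The proof treats the limit shape as a slowly varying isoradial triangulation and
studies the bi-local second variation of the Kasteleyn determinant. An exact
identity along the rows of the lattice controls the boundary, and a reflection
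of two independent tilings compares different heights of the holes.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Purpose and motivation}
The subject of this paper is the law of a uniformly random lozenge tiling of a
large domain with holes.

The height function of a random tiling concentrates around a limit shape
\cite{CKP}. Kenyon and Okounkov \cite{KO} showed that its liquid region carries
a natural complex structure, and predicted that the fluctuations are the
Gaussian free field (GFF) of this structure. A hole brings a new degree of
freedom, since its height relative to the exterior is a random integer. The
conjecture for this situation is stated in \cite[Lecture 24]{Gor}. Given the
heights of the holes one should see a GFF, and the heights themselves should
follow a discrete Gaussian law governed by the same Dirichlet energy.

The known cases rest on special boundary conditions. Bufetov and Gorin \cite{BG}
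obtained the GFF for a hexagon with a hole of fixed height. The closest result
to ours is due to Borot, Gorin and Guionnet \cite{BGG}, who treat gluings of
trapezoids through discrete $\beta$-ensembles. For dominoes in domains of
Temperleyan type, which have no frozen region, see Kenyon \cite{Ken00},
Nicoletti \cite{Nic}, and Chelkak and Deiman \cite{CD}. For domains without
holes, where the discrete component is absent, we refer to
\cite{Ken08,Pet,BLR,Las} and to the recent work of Huang on polygons \cite{Hua}.

Our approach has a parallel in the method of David and Scott \cite{DS}. They deform an
isoradial triangulation at two distant places and isolate the cross term in the
second variation of a log-determinant. Kenyon's isoradial asymptotics
\cite{Ken02} then show that this \emph{bi-local} term has a scaling limit which
does not depend on the lattice. The same term governs tilings. The covariance of
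two dimers is $-\operatorname{tr}(\delta_1K\,K^{-1}\delta_2K\,K^{-1})$, where
$K$ is the Kasteleyn matrix, and every liquid slope is an isoradial
triangulation. We share with \cite{DS} this point of view, and borrow their
name for this term. None of their theorems
is needed.

Three difficulties have to be overcome. (1) The slope varies by a finite amount
across the domain, so there is no formula for $K^{-1}$. (2) The boundary is
arbitrary at the scale of the lattice. (3) Tilings whose holes have different
heights are not related by local moves, and their numbers must be compared up to
a factor $1+o(1)$.

For (1), a count of sign changes shows that every column of $K^{-1}$ is locally
an isoradial plane wave. For (2), an exact identity along rows shows that
correlations can only reach places where the tiling is liquid. For (3), we write
a ratio of partition functions as a connection probability for two tilings, and
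compute it by a Gaussian identity.

\subsection{The concepts}

\subsubsection{Domains, holes and heights}
We identify the faces of the honeycomb lattice with the triangular lattice $\TT$
generated by three unit vectors with $e_1+e_2+e_3=0$. Area is normalized so that
$\TT$ has density one, and $\partial_j$ is the derivative along $e_j$. The
honeycomb edge $e$ which separates $x$ from $x+e_j$ has \textbf{type} $j$, and
we put $\nabla f(e)=f(x+e_j)-f(x)$. The ball $B(y,r)$ for the graph distance $d$
of $\TT$ is a hexagon. Its vertices and edges are those of its faces.

A \textbf{domain} is a finite subgraph $R$ of the honeycomb lattice which has a
perfect matching, that is, a lozenge tiling. A face is \textbf{free} if its six
edges belong to $R$. The other faces are grouped according to the face of the
plane graph $R$ in which they lie. This gives the \textbf{exterior} $X_0$ and
the \textbf{holes} $X_1,\dots,X_g$.

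Fix a perfect matching $M_0$. The \textbf{height function} of a perfect matching
$M$ is defined by
\[
\nabla h(e)=1_{e\in M}-1_{e\in M_0},\qquad h=0\ \text{on }X_0 .
\]
It is single valued even if a hole contains unequal numbers of black and white
vertices. It takes a constant value $n_j$ on $X_j$. We write $Z(n)$ for the
number of tilings with given $n=(n_1,\dots,n_g)$.

\subsubsection{Slopes and isoradial triangulations}
A \textbf{slope} is a triple $\rho=(\rho_1,\rho_2,\rho_3)$ of positive numbers
with sum one. Let $z=z(\rho)$ be the point of the upper half plane such that the
triangle $1,0,z$ has angles $\pi\rho_1,\pi\rho_2,\pi\rho_3$ at these three
vertices, and put
\[
t_1=z,\qquad t_2=1-z,\qquad t_3=-1 .
\]
The linear map $\zeta$ with $\zeta(e_j)=t_j$ sends $\TT$ to an isoradial
triangulation.

\subsubsection{The liquid region and its Laplacian}
Let $R_N$ be domains with $g$ holes whose free faces lie in $B(0,N)$. Write
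$p(e)$ for the probability that $e\in M$, and $p_j(x)$ for its value on the edge
between $x$ and $x+e_j$. The sequence is \textbf{convergent} if
\begin{enumerate}
\item each $N^{-1}X_j$ has a Hausdorff limit $\mathsf X_j$ in the Riemann sphere
which is not a point;
\item the functions $p_j(N\,\cdot)$ have weak limits $\rho_j$ on the complement
$\Omega$ of these sets.
\end{enumerate}
Every sequence with holes of diameter at least $cN$ has a convergent
subsequence.

The \textbf{liquid region} $\cL$ is the set of points of $\Omega$ near which all
$\rho_j$ are essentially bounded below by a positive constant. On $\cL$ the
slope $\rho$ is smooth (Fact~\ref{f:local}). The Kenyon--Okounkov complex
structure is the one for which $\zeta$ is complex linear on each tangent plane.
Its Dirichlet energy and Laplacian are given by the cotangent formula:
\[
\cE(f)=\int\sum_j\cot(\pi\rho_j)(\partial_jf)^2,\qquad
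\Delta f=-\sum_j\partial_j\big(\cot(\pi\rho_j)\,\partial_jf\big).
\]
Let $G$ be the Dirichlet (minimal positive) Green function of $\Delta$ on $\cL$.
For a test function $\varphi$ we put
$\langle f,\varphi\rangle=N^{-2}\sum_xf(x)\varphi(x/N)$ if $f$ is defined on
$\TT$, and $\langle f,\varphi\rangle=\int f\varphi$ in the continuum. The
\textbf{GFF} is the centered Gaussian field with covariance $G/\pi$. Convergence
to it means convergence in law of the pairings with smooth compactly supported
functions.

\subsection{The main results}

\subsubsection{Holes at prescribed heights}
We need a preliminary statement in which the holes cannot move.

\begin{Prop}\label{p:pinned}
Condition the uniform tiling of $R_N$ on any admissible heights of the holes,
and suppose that the conditioned sequence is convergent. Then $h-\EE h$
converges to the GFF on $\cL$, and the covariances of its pairings converge.
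\end{Prop}

\subsubsection{The law of the heights of the holes}

\begin{Thm}\label{t:main}
Let $R_N$ be a convergent sequence of uniformly tiled domains with $g\ge1$
holes. Suppose that $\cL$ has a component $\Sigma$ whose complement in the
sphere has exactly $g+1$ components $S_0,\dots,S_g$, with
$\mathsf X_j\subset S_j$. Let $H_j$ be the harmonic function on $\Sigma$ with
boundary value $1$ at $S_j$ and $0$ at the other $S_i$.

\textup{(i)} There are points $c_N\in\mathbb R^g$ such that the total variation
distance between the law of $(n_1,\dots,n_g)$ and the probability measure on
$\mathbb Z^g$ proportional to
\[
\exp\Big(-\frac\pi2\,\cE\Big(\sum_{j=1}^g(n_j-c_{N,j})H_j\Big)\Big)
\]
tends to zero.

\textup{(ii)} The field $h-\EE h-\sum_j(n_j-\EE n_j)H_j(\cdot/N)$ converges to
the GFF on $\Sigma$, and is asymptotically independent of $(n_1,\dots,n_g)$.
\end{Thm}

\begin{Rem}
The hypothesis on $\Sigma$ says that the liquid region has the topology of the
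domain. It is what gives a meaning to the functions $H_j$ of the conjecture. As
in the conjecture, the center $c_N$ depends on $N$ and is not specified.
\end{Rem}

\subsection{Plan of the paper}
Section~\ref{s:models} introduces a class of models which is stable under
conditioning, and states the results we quote. Section~\ref{s:ward} proves the
identity along rows. Section~\ref{s:kast} studies the columns of $K^{-1}$.

Sections~\ref{s:bilocal} and~\ref{s:boundary} study the bi-local term, first in
the liquid region and then at its boundary. Section~\ref{s:scaling} proves
Proposition~\ref{p:pinned}. Section~\ref{s:lift} lifts the holes and proves
Theorem~\ref{t:main}. Section~\ref{s:disc} lists what remains open. The proofs
of two lemmas are in the appendices.

\section{Pinned models and their basic properties}\label{s:models}

\subsection{Definitions}

\begin{Def}
A \textbf{pinned model} consists of a finite set $V\subset\TT$ of free faces, a
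set $M_0$ of edges covering each vertex of these faces exactly once, and integer
values on the \textbf{pinned} faces $\TT\setminus V$. Its configurations are the
integer functions $h$ on $\TT$ with these values such that
$1_e:=1_{e\in M_0}+\nabla h(e)\ge0$ for every edge $e$ at such a vertex. They
carry the uniform measure. The \textbf{holes} are the bounded components of
$\TT\setminus V$. The model is \textbf{simple} if it has none.
\end{Def}

A domain with prescribed $n$ is a pinned model, and so is a pinned model
conditioned on the heights of some faces. A sequence of pinned models is
\textbf{convergent} if $V\subset B(0,N)$, the holes are bounded in number and
have diameter at least $cN$, the sets $N^{-1}(\TT\setminus V)$ converge, and the
$p_j(N\cdot)$ converge weakly on the complement $\Omega$ of the limit. We prove
Proposition~\ref{p:pinned} for all such sequences. On a simply connected patch
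we also use the \textbf{absolute height} $\hh$, defined by
$\nabla\hh(e)=1_e-1/3$. It differs from $h$ by a deterministic function.

For a simple model, let $R$ be the graph formed by the edges of the free faces,
with the vertices covered by other edges deleted. All its bounded faces are
hexagons, and the configurations are its perfect matchings. If $K$ is its
white-to-black adjacency matrix, then \cite{Ken97}
\begin{equation}\label{e:det}
\PP(w_1b_1,\dots,w_kb_k\in M)=\det\big[K^{-1}(b_i,w_j)\big].
\end{equation}

\subsection{Monotonicity and concentration}
All constraints bound differences of heights. They are therefore preserved by
pointwise maxima, minima and the addition of constants. The next two facts are
the standard consequences; see \cite{CEP,She}.

\begin{Fact}\label{f:mono}
Increasing functions of $h$ are positively correlated. The law of $h$ is
stochastically increasing in the pinned values. Changing these values by at most
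$k$ changes $\EE h$ by at most $k$.
\end{Fact}

\begin{Fact}\label{f:conc}
In a pinned model, and in a domain whose holes are not pinned, $h(x)-h(y)$
deviates from its mean by at least $t$ with probability at most
$2e^{-t^2/2d(x,y)}$.
\end{Fact}

For the second one, normalize the heights at $y$, reveal them along a geodesic
to $x$, and apply Azuma's inequality.

Suppose that we reveal the heights on some set of faces. By Fact~\ref{f:conc}
the conditional mean of $h$ is everywhere within $N^{2/3}$ of $\EE h$, except
with a probability smaller than any power of $N$. We call such outcomes
\textbf{typical}. Along any sequence of typical outcomes for which the rescaled
revealed sets converge, $\rho$ is unchanged, and the liquid region is $\cL$
minus the limit set.

\subsection{The local law}
Let $\PP_\rho$ be the ergodic Gibbs measure with dimer densities $\rho$
\cite{She,KOS}.

\begin{Fact}\label{f:local}
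Let $r\to\infty$ along pinned models with $B(y,r)\subset V$. Suppose that the
$p_j(y+r\,\cdot)$ converge weakly on the unit hexagon to functions $\rho_j$ with
a positive lower bound. Then $\rho$ is smooth, $z=z(\rho)$ solves
\begin{equation}\label{e:burgers}
\partial_1z+z\,\partial_3z=0,
\end{equation}
and the configuration around $y+rx$ converges to $\PP_{\rho(x)}$, locally
uniformly in the interior point $x$.
\end{Fact}

Indeed, condition on the lozenges which cross the boundary of the hexagon. For
typical outcomes, $\rho$ is the slope of the minimizer in the variational
principle of \cite{CKP}. The Euler--Lagrange equation is uniformly elliptic, so
$\rho$ is smooth, and it is equivalent to \eqref{e:burgers} by \cite{KO}. The
last assertion is Aggarwal's theorem \cite[Theorem 1.5]{Agg}: for simply
connected domains approximating a piecewise smooth one, with convergent boundary
heights, the local statistics at any liquid point converge to the Gibbs measure
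of the local slope.

Equation \eqref{e:burgers} says that $z$ is holomorphic. Let $s,s'$ be the
linear functions with $\zeta=zs+s'$, so that $s(e_1)=1$, $s(e_2)=-1$,
$s(e_3)=0$. Then $zs+s'$ is holomorphic too. Hence $\Im z$ and $s\Im z$ are
harmonic. Since $\cot\pi\rho_1+\cot\pi\rho_2=1/\Im z$, every smooth $\phi$
satisfies
\begin{equation}\label{e:ridge}
\Delta\big(\phi(s)\Im z\big)=-\phi''(s).
\end{equation}
In particular $G$ exists. We shall also use
\begin{equation}\label{e:P}
\partial_1^2f+\partial_3\big(2\Re z\,\partial_1f+|z|^2\partial_3f\big)
=-\Im z\;\Delta f .
\end{equation}
Both sides have the same principal part and annihilate holomorphic functions.

\begin{Def}
A ball is \textbf{$\epsilon$-liquid} if it lies in $V$ and all its edges have
$p(e)\ge\epsilon$. The \textbf{local slope} $\rho(y)$ is formed by the
probabilities of the three edges at a chosen vertex of $y$.
\end{Def}

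By Fact~\ref{f:local} and compactness, the law near the center $y$ of a large
$\epsilon$-liquid ball is close to $\PP_{\rho(y)}$, uniformly in the model.

\subsection{Plane waves}
The \textbf{plane waves} of slope $\rho$ are the functions $\psi^\bullet$ and
$\psi^\circ$ on black and white vertices with
$\psi^\bullet(b)\psi^\circ(w)=t_j$ on each edge $wb$ of type $j$. They are
unique up to reciprocal constants and are annihilated by the adjacency matrix.
Translation by $e_k$ multiplies them by reciprocal numbers of argument
$\pm\pi(1-\rho_k)$. The measure $\PP_\rho$ satisfies \eqref{e:det} with a kernel
$K_\rho^{-1}$. In our gauge, Kenyon's asymptotic formula \cite{Ken02,KOS} reads
\begin{equation}\label{e:flat}
K_\rho^{-1}(b,w)=\pm\frac1\pi\Im\frac{\psi^\bullet(b)\psi^\circ(w)}{\zeta(b-w)}
+O\Big(\frac{|\psi^\bullet(b)\psi^\circ(w)|}{|b-w|^2}\Big).
\end{equation}

\section{A Ward identity along rows}\label{s:ward}

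\subsection{The identity}
Consider a pinned model with $V\subset B(0,N)$, and put
\[
\Gamma(x,y)=\Cov(h(x),h(y))\ge0,\qquad U(y)=N^{-2}\sum_x\Gamma(x,y).
\]
The \textbf{rows} are the level lines of $s$ in $\TT$. Everything below also
holds for the two other directions of rows. Let $m_s$ be the sum of $h$ over the
free faces of row $s$, and let $\cF_s$ be generated by all the other rows. The
following cancellation is the one behind the dynamics of Luby, Randall and
Sinclair \cite{LRS}; see also \cite{Wil,LT}. What we need is the sign of the
boundary term.

\begin{lemma}\label{l:row}
$\Xi_s:=\EE[m_{s+1}-2m_s+m_{s-1}\mid\cF_s]$ is an increasing function of $h$.
\end{lemma}

\begin{proof}
Let $x_k=x_0+ke_3$, $1\le k\le L$, be a maximal segment of free faces of the
row. Put
\[
a_k=\min_{j=1,2}\hh(x_k+e_j)+\tfrac13,\qquad
b_k=\max_{j=1,2}\hh(x_k-e_j)-\tfrac13 .
\]
Given $\cF_s$, the constraints are that $b_k\le\hh(x_k)\le a_k$ and that
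$\hh(x_k)+k/3$ is nondecreasing for $0\le k\le L+1$. The sequences $a_k+k/3$ and
$b_k+k/3$ are nondecreasing. The largest and smallest solutions are therefore
$\hh^+_k=\min(a_k,a_k')$ and $\hh^-_k=\max(b_k,b_k')$, where
$a_k'=\hh(x_{L+1})+(L+1-k)/3$ and $b_k'=\hh(x_0)-k/3$ are deterministic.

We have $\hh_k^+-\hh_k^-\in\{0,1\}$. The indices where this difference is $1$
and $\hh^-_k+k/3$ has a given value form an interval, called a \textbf{tower}.
Distinct towers are independent. A tower of $\ell$ faces has $\ell+1$ equally
likely states, one for each position of its unique dimer of type 3. Hence the
conditional mean of $2\sum\hh(x_k)$ is $\sum(\hh^+_k+\hh^-_k)$.

Since $x_k-e_1=x_{k+1}+e_2$ and $x_k-e_2=x_{k+1}+e_1$, we have
$b_k+a_{k+1}=\hh(x_k-e_1)+\hh(x_k-e_2)$ for $0\le k\le L$. These pairs of faces
are disjoint for distinct segments. Up to a constant, $\Xi_s$ is thus the sum
over the segments of
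\begin{equation}\label{e:defect}
b_0+a_{L+1}+\sum_{k=1}^L\big[(a_k-a_k')_+-(b_k'-b_k)_+\big],
\end{equation}
plus the heights of the free faces of rows $s\pm1$ which are adjacent to no
segment. Every term is increasing.
\end{proof}

Write $\delta^2$ for the second difference in $s$. Every random variable $X$
satisfies
\begin{equation}\label{e:wardX}
\Cov(\delta^2m_s,X)=\Cov(\Xi_s,X)-2\,\EE\Cov(m_s,X\mid\cF_s).
\end{equation}
For $X=h(y)$ the last term vanishes unless $s=s(y)$, and it then equals
$-\mu(y)$, where
\[
\mu(y)=\EE\,\frac{j(\ell+1-j)}{\ell+1}.
\]
Here $y$ is the $j$-th face of a tower of length $\ell$, and the fraction is
zero if $y$ is in no tower. Put $\Gamma_y(s)=\Cov(m_s,h(y))$. For $\phi\ge0$ on
$[-N-1,N+1]$, summation by parts and Fact~\ref{f:mono} give the \textbf{Ward
identity}
\begin{equation}\label{e:ward}
-\sum_s\Gamma_y(s)\,\delta^2\phi(s)
=\phi(s(y))\mu(y)-\Cov\Big(\sum_s\phi(s)\Xi_s,\,h(y)\Big)
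\le\phi(s(y))\mu(y).
\end{equation}
The choices $\phi=4-(s/N)^2$ and $\phi=3N-|s-s_0|$ yield
\begin{equation}\label{e:Umu}
U(y)\le2\mu(y),\qquad \Gamma_y(s_0)\le2N\mu(y).
\end{equation}

\subsection{Simple models}

\begin{lemma}\label{l:simple}
Consider a simple model.

\textup{(a)} If $e,e'$ are consecutive edges of $y$, then $U(y)p(e)\le2p(e')$.
Hence $U\le2$. If $U(y)>0$, all edges of $y$ have positive probability. If
$U\ge\theta>0$ on the three faces at a vertex, its three edges have
$p\ge\theta/6$.

\textup{(b)} If $|\varphi|\le1$, then $\EE\langle h-\EE h,\varphi\rangle^4\le C$.
\end{lemma}

\begin{proof}
(a) We may assume that $U(y)>0$ and that $e$ has type 3. Let $b,w$ be the two
opposite vertices of $y$ which lie on no edge of type 3 of $y$. We have
$\mu(y)=\sum_I\PP(\mathcal A_I)$, where $I$ runs over the intervals of the row
containing $y$, and $\mathcal A_I$ is the event that $I$ lies in a tower whose
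dimer of type 3 is at the left end of $I$.

On $\mathcal A_I$ the boundary cycle of $I$ is alternating. Remove $b$ and $w$,
and rematch the two remaining arcs of this cycle. We get a perfect matching of
$R\setminus\{b,w\}$ in which the dimers of type 3 of the row nearest to $y$ are
the two ends of $I$. This map is injective. Since $b$ and $w$ lie on a common
face, all such matchings have the same sign in the cofactor of $K$. So
$\mu(y)\le|K^{-1}(b,w)|$.

If $e''$ is the other edge of $y$ next to $e$, then \eqref{e:det} gives
$|K^{-1}(b,w)|\,p(e)=|\Cov(1_{e'},1_{e''})|\le p(e')$. Now use \eqref{e:Umu}.
The consequences follow by taking for $e$ the most probable edge of the face, or
of the vertex.

(b) Reveal the faces one at a time, each adjacent to a pinned or revealed face.
All conditional models are simple. The resulting martingale has bounded
increments by Fact~\ref{f:mono}, and its remaining conditional variance is
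bounded at all times by (a). The John--Nirenberg inequality for martingales
applies.
\end{proof}

\subsection{Cutting the holes open}

\begin{lemma}\label{l:cut}
Suppose there are at most $g$ holes, of diameter at least $cN$. For each $y$
there are at most $g$ rows, at distance at least $cN/2$ from $y$, such that the
model conditioned on these rows is simple and its function $U'$ satisfies
$U(y)\le C_{c,g}\,\EE U'(y)$. In particular $U\le C$.
\end{lemma}

\begin{proof}
It suffices to remove one hole. For one of the three directions, some row $s_0$
meets this hole and has $|s_0-s(y)|\ge cN/2$. Conditioning on it joins the hole
to the exterior and creates no new hole. Let $X$ be the conditional mean of
$h(y)$, an increasing function. Write $\Gamma_y=\Gamma^1+\Gamma^2$, with
$\Gamma^1(s)=\Cov(m_s,X)$. Then $\Gamma^2\ge0$ has sum $N^2\EE U'(y)$. By
\eqref{e:wardX}, $\delta^2\Gamma_y\ge0$ except at $s(y)$, and
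$\delta^2\Gamma^1\ge0$ except at $s_0$.

Split $4-(s/N)^2=\phi_1+\phi_2$ into nonnegative functions with
$\phi_1(s(y))=0$, $\phi_2(s_0)=0$ and $|\delta^2\phi_2|\le CN^{-2}$. Then
\[
2U(y)=-\sum\Gamma_y\,\delta^2\phi_1-\sum\Gamma^1\delta^2\phi_2
-\sum\Gamma^2\delta^2\phi_2\le C\,\EE U'(y).\qedhere
\]
\end{proof}

\subsection{The limit of the contact term}
Along a convergent sequence,
\begin{equation}\label{e:mu}
\mu(N\,\cdot)\longrightarrow\frac{\Im z}{\pi}\quad\text{locally uniformly on }\cL .
\end{equation}
Indeed, a tower contains only one dimer of type 3. By Facts~\ref{f:conc}
and~\ref{f:local} the length of the tower through a liquid point therefore has a
uniformly exponential tail, and $\mu$ converges to its value under $\PP_\rho$.
This value is the mean number of admissible jumps of a dimer of type 3 across
$y$ in a given direction. Chhita and Ferrari \cite[Theorem 2.7]{CF} proved that
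it equals $\Im z/\pi$.

\section{The inverse Kasteleyn matrix and its asymptotics}\label{s:kast}

In this section the model is simple. A \textbf{column} is a function
$F=K^{-1}(\cdot,w_0)$, and $w_0$ is its \textbf{pole}. All statements also hold
for the functions $K^{-1}(b_0,\cdot)$, with the colors exchanged. For an edge
$e=w_0b_0$ we put
\[
u_e(x)=\Cov(1_e,h(x)),\qquad F^\bullet=K^{-1}(\cdot,w_0),\qquad
F^\circ=K^{-1}(b_0,\cdot).
\]
By \eqref{e:det}, the gradient of $u_e$ is the bi-local term
\begin{equation}\label{e:bilocal}
\nabla u_e(wb)=-F^\bullet(b)F^\circ(w),\qquad wb\ne e .
\end{equation}

\subsection{Counting sign changes}
A face is \textbf{monochromatic} for a real function $F$ if $F$ has the same
strict sign at its three black vertices. The following count is the one behind
the T-graphs of Kenyon and Sheffield \cite{KS}.

\begin{lemma}\label{l:sign}
Give the edges of $R$ generic positive weights. Let $B\subset V$ be a ball whose
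edges have positive probability, and let $F$ be a real linear combination of $k$
columns. Then at most $k-1$ faces of $B$ are monochromatic. If $k=1$, then $F$
vanishes everywhere or nowhere on $B$.
\end{lemma}

\begin{proof}
Being monochromatic is an open condition, so we may take generic coefficients.
Fix a perfect matching $M$. The entry $K^{-1}(b,w)$ is nonzero exactly when an
alternating path, beginning and ending in $M$, joins $w$ to $b$. Hence every
neighbor of the support of $F$ is matched into this support. Let $R'$ be a
component of the graph induced by the support and its neighbors. It has equally
many black and white vertices, say $m$ of each, and all edges leaving it start
at white vertices. No perfect matching uses such an edge. So $B$ lies in $R'$ or
is disjoint from it.

The bounded faces of $R'$ are hexagons. Otherwise one of them would contain a
nonempty set of vertices of degree 3, matched among themselves, such that the
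edges leaving this set exist and all start at black vertices. Counting degrees
shows that this is impossible.

If $R'$ has $E$ edges, it has $f=E-2m+1$ hexagons. There are $E$ corners at
white vertices, each lying between two black neighbors. At a white vertex which
is not a pole, $KF=0$ forces $F$ to change sign in at least two corners. So at
most $E-2(m-k)=f-1+2k$ corners have no change of sign. A hexagon has three such
corners if it is monochromatic and one otherwise.
\end{proof}

\begin{lemma}\label{l:max}
For every real $t$, each finite component of $\{u_e>t\}$ or of $\{u_e<t\}$
contains a face adjacent to $e$.
\end{lemma}

\begin{proof}
By continuity it suffices to treat generic weights, and we may assume that $e$
is an edge of $R$ with $p(e)>0$. Let $x$ be an extremal face of a finite
component which avoids $e$. For a single column, the graph $R'$ above is
connected, and $\nabla u_e$ vanishes off it. If $x$ were in its unbounded face,
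$u_e$ would be constant along a path from $x$ to infinity. So $x$ is a hexagon
of $R'$, and $F^\bullet$ does not vanish on it. Neither does $F^\circ$.

At an extremum, \eqref{e:bilocal} is then positive on three alternate edges of
$x$ and negative on the other three. But the product of $F^\bullet F^\circ$ is
the same over both triples.
\end{proof}

\subsection{The triangles attached to a real solution}\label{ss:tri}
We use the complex values of a real solution in the sense of Chelkak, Laslier
and Russkikh \cite{CLR}. Call a complex solution of $K\Psi=0$ on a ball a
\textbf{frame} if, near each face, it is close in relative error to
$\Lambda\circ\psi^\bullet$. Here the slope has entries at least $\epsilon$, and
$\Lambda$ is a real linear map of bounded distortion and fixed orientation. Both
may depend on the face.

The three values of $\psi^\bullet$ around a white vertex are proportional to
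$t_j$, and those on a face are proportional to $1/t_j$. In both cases they
positively span the plane. The same holds for $\Psi$, uniformly.

Let $F$ be a real solution. For each white $w$ there is a unique
$\lambda_w\in\mathbb C$ with $F(b)=\Re(\lambda_w\Psi(b))$ at the three
neighbors $b$ of $w$. The three points $\lambda_w$ around a black vertex $b$ lie
on the line $\{c:\Re(c\Psi(b))=F(b)\}$. The three points $\lambda_w$ on a face
$x$ are the vertices of the triangle $\tau_x$ bounded by three such lines. This
has the following consequences.

\smallskip
\noindent\textbf{(T1)} Each $\tau_x$ is a point, or has angles bounded below and
a fixed orientation. A point $c$ is interior to $\tau_x$ exactly when $x$ is
monochromatic for $F-\Re(c\Psi)$.

\smallskip
\noindent\textbf{(T2)} Extend $\lambda$ affinely to the triangles of the lattice
of white vertices, and let $\mathcal C_k$ be the hexagonal contour of radius $k$
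in this lattice. The winding number of $\lambda(\mathcal C_k)$ around a generic
point is, up to sign, the number of $\tau_x$ inside the contour which cover this
point. Hence all values of $\lambda$ inside $\mathcal C_k$ lie in the convex hull
of $\lambda(\mathcal C_k)$.

\smallskip
\noindent\textbf{(T3)} Each edge of $\lambda(\mathcal C_k)$ is a side of some
$\tau_x$. By the Cauchy--Schwarz inequality, for any metric and $k_2\ge2k_1$,
\[
\min_{k_1\le k\le k_2}\big(\operatorname{diam}\lambda(\mathcal C_k)\big)^2
\le\frac{C}{\log(k_2/k_1)}\sum_{x\text{ inside }\mathcal C_{k_2+1}}
(\operatorname{diam}\tau_x)^2 .
\]

\subsection{Columns are plane waves}

\begin{lemma}\label{l:entries}
If $B(0,r)$ is $\epsilon$-liquid, $r\to\infty$ and $\rho(0)\to\rho$, then
$K^{-1}\to K_\rho^{-1}$ entrywise.
\end{lemma}

The proof is in Appendix~\ref{a:entries}.

\begin{Prop}\label{p:wave}
Given $\epsilon,\delta>0$ and $\ell$, there is $r$ with the following property.
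If $B(y,r)$ is $\epsilon$-liquid and $F$ is a column with pole outside it, then
for some $c\in\mathbb C$
\[
|F-\Re(c\psi^\bullet)|\le\delta\,|c\psi^\bullet|\quad\text{on }B(y,\ell),
\]
where $\psi^\bullet$ has slope $\rho(y)$. The same holds for all generic weights
close enough to $1$.
\end{Prop}

\begin{proof}
The first statement follows from the second by continuity. Take a sequence of
counterexamples with $r\to\infty$, $y=0$ and $\rho(0)\to\rho$, with weights so
close to $1$ that Lemma~\ref{l:entries} applies. By Lemma~\ref{l:sign}, $F$ has
no zero and no monochromatic face on the ball.

Fix $L\gg\ell$. Choose two white vertices $w_1,w_2$ with a common neighbor, at a
fixed distance much larger than $L$. The ratio
$\psi^\circ(w_1)/\psi^\circ(w_2)$ is not real. By \eqref{e:flat} and
Lemma~\ref{l:entries}, a complex combination $\Psi$ of the columns with poles
$w_1,w_2$ is as close as we like to $\psi^\bullet$ on $B(0,2L)$. Use it as a
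frame, and normalize $|\lambda_{w_*}|=1$ at a white vertex $w_*$ of the face
$0$.

The function $F-\Re(c\Psi)$ has three poles. By Lemma~\ref{l:sign} and (T1), no
point is interior to more than two triangles, so their spherical areas have a
bounded sum. A triangle with angles bounded below has spherical area at least a
constant times the square of its spherical diameter. (If its point nearest to
$0$ is $q$, shrink it towards $q$ until its diameter is at most $1+|q|$.) By
(T3), for some $k\in[2\ell,L]$ the curve $\lambda(\mathcal C_k)$ has spherical
diameter at most $C(\log(L/\ell))^{-1/2}$.

Suppose this curve avoids the disk $|c|\le3$. No triangle contains $0$, so the
winding number vanishes on the disk. Every triangle which meets its interior is
then a point. So $\lambda=\lambda_{w_*}$ all the way to $\mathcal C_k$, which is
absurd. Hence the curve has small Euclidean diameter, and by (T2) $\lambda$ is
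nearly constant on $B(0,\ell)$. For large $L$ this is a contradiction.
\end{proof}

Write $|F|(y)$ for the largest value of $|F|$ on the face $y$. For small
$\delta$ it is comparable to $|c\psi^\bullet|$ there. In particular its values
on adjacent faces deep inside a liquid ball are comparable. The next lemma,
proved in Appendix~\ref{a:edge}, extends this up to the rim of the ball.

\begin{lemma}\label{l:edge}
Let $r$ be large in terms of $\epsilon$. Suppose that $B(y,r)$ is
$\epsilon$-liquid, that $B(y,r+1)\subset V$, and that all edges of $B(y,r+1)$
have positive probability. Then every column with pole outside $B(y,r+1)$
satisfies $|F|\le C_{\epsilon,r}|F|(y)$ on $B(y,r+1)$.
\end{lemma}

\subsection{Translating a column}
Let $v$ be the vector from the neighbor of type 3 of a white vertex to its
neighbor of type 1. Put $TF(b)=-F(b+v)$. Then $T\psi^\bullet=z\psi^\bullet$, and
$T$ preserves the equation $KF=0$ away from the boundary and the pole.

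\begin{lemma}\label{l:holder}
Let $B(y,r)$ be $\epsilon$-liquid with $r$ large, and let $F$ be a column with
pole outside it and $|F|(y)\ne0$. For each white $w$ of $B(y,r/2)$ there are
real numbers $\alpha_w,\beta_w$ such that
\[
T^2F=\alpha_wTF-\beta_wF\quad\text{at the three neighbors of }w .
\]
As $r\to\infty$ they are uniformly close to $2\Re z$ and $|z|^2$, computed from
the local slope. Their oscillation on $B(y,k)$ is at most $C(k/r)^a$ for
$1\le k\le r/2$, where $a>0$ and $C$ depend only on $\epsilon$.
\end{lemma}

\begin{proof}
By Proposition~\ref{p:wave}, $F+iTF$ is a frame. Apply Section~\ref{ss:tri} to
the real solution $T^2F$. Then $\lambda_w=-\beta_w-i\alpha_w$, and the first
claim follows from $z^2=2\Re z\cdot z-|z|^2$.

Let $d_x=\operatorname{diam}\tau_x$, and let $\osc(k)$ be the oscillation of
$\lambda$ inside $\mathcal C_k$. Let $\chi$ be a cutoff between the radii $2k$
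and $3k$. By (T1) and Stokes' formula,
\[
\sum\chi^2d_x^2\le C\Big|\int\chi^2d\lambda\wedge d\bar\lambda\Big|+C\osc(4k)^2
\le C\osc(4k)\sum\frac{\chi\,d_x}{k}+C\osc(4k)^2 .
\]
Hence $\sum\chi^2d_x^2\le C\osc(4k)^2$. With (T2) and (T3) this gives
$\osc(k)\le\frac12\osc(Lk)$ for a large constant $L$. As $\lambda$ is bounded,
iteration finishes the proof.
\end{proof}

\section{The bi-local term in the liquid region}\label{s:bilocal}

\subsection{The conjugate function}
Let $u=u_e$ in a simple model. On a liquid ball away from $e$ we define
$\tilde u$ by
\[
\nabla\tilde u(wb)=-TF^\bullet(b)\,F^\circ(w).
\]
The right side sums to zero around each vertex, so $\tilde u$ is defined locally
up to a constant. We extend $u$ and $\tilde u$ affinely to the triangles of
$\TT$.

\begin{lemma}\label{l:linear}
Given $\epsilon$ and $\ell$ there is $r_0$ such that, if $B(y,r_0)$ is
$\epsilon$-liquid and contains no endpoint of $e$, then for some
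$\kappa=\kappa(y)\in\mathbb C$ and all $x\in B(y,\ell)$
\begin{align*}
u(x)-u(y)&=\Re\big(\kappa\,\zeta(x-y)\big)+O(|\kappa|),\\
\tilde u(x)-\tilde u(y)&=\Re\big(z\kappa\,\zeta(x-y)\big)+O(|\kappa|).
\end{align*}
Moreover $|\kappa|$ is comparable to $|F^\bullet|(y)\,|F^\circ|(y)$. The implied
constants depend on $\epsilon$ but not on $\ell$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{p:wave} to $F^\bullet$ and $F^\circ$ with
$\delta\le1/\ell$. On an edge of type $j$,
\[
2\Re(c\psi^\bullet)\Re(c'\psi^\circ)
=\Re(cc't_j)+\Re\big(c\psi^\bullet\,\overline{c'\psi^\circ}\big).
\]
Put $\kappa=-cc'/2$. Along $e_k$ the expression in the last term is a geometric
sequence of ratio $e^{\pm2\pi i\rho_k}$, so its partial sums are $O(|\kappa|)$.
Sum along a path made of two straight segments. For $\tilde u$, replace $c$ by
$zc$.
\end{proof}

\subsection{The gradient estimate}
On the triangle of $\TT$ around a white vertex $w$, the definition of $T$ and
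Lemma~\ref{l:holder} give the exact relations
\[
\partial_3\tilde u=-\partial_1u,\qquad
\partial_1\tilde u=\alpha_w\partial_1u+\beta_w\partial_3u .
\]
On a black triangle, each $\partial_j$ has the same value as on the white
triangle across its side parallel to $e_j$. Insert this into
$\int d\tilde u\wedge d\varphi=0$. For Lipschitz functions $\alpha,\beta$ put
$P=\partial_1^2+\partial_3(\alpha\partial_1+\beta\partial_3)$. For compactly
supported $\varphi$ we get
\begin{equation}\label{e:weak}
\Big|\int u\,P^*\varphi\Big|\le C\sup|\nabla u|
\int\big(\mathrm{err}\,|D\varphi|+|D^2\varphi|\big),
\end{equation}
where $\mathrm{err}=|\alpha_w-\alpha|+|\beta_w-\beta|+|D\alpha|+|D\beta|$. The
supremum is taken near the support of $\varphi$, and the factors of the
integrand are maximized over unit neighborhoods.

\begin{Prop}\label{p:grad}
If $B(y,r)$ is $\epsilon$-liquid and contains no endpoint of $e$, then on the
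edges of $y$
\[
|\nabla u_e|\le C_\epsilon\,r^{-3}\sum_{B(y,r)}|u_e| .
\]
\end{Prop}

\begin{proof}
We may assume that $r$ is large, $y=0$ and $|F^\bullet|(0)\neq0$. Take constant
$\alpha,\beta$, equal to $\alpha_w,\beta_w$ at a vertex of the face $0$. Then
$P$ is the Laplacian in suitable linear coordinates. For $1\ll\ell<L\ll r$, let
$\omega_\ell,\omega_L$ be smooth probability densities at the scales $\ell$ and
$L$, radial in these coordinates. Then $\omega_\ell-\omega_L=P\Phi$, where
$\Phi$ is supported in $B(0,L)$ and $|D^k\Phi|\le C(|x|+\ell)^{-k}$ for
$k=1,2,3$. By \eqref{e:weak} with $\varphi=\partial_j\Phi$ and
Lemma~\ref{l:holder},
\[
\Big|\int\omega_\ell\,\partial_ju\Big|\le CL^{-3}\sum_{B(0,r)}|u|
+C\big((L/r)^a+\ell^{-1}\big)\sup_{B(0,r/2)}|\nabla u| .
\]
By Lemma~\ref{l:linear} the integral on the left is
$\Re(\kappa t_j)+O(|\kappa|/\ell)$, and $|\nabla u|\le C|\kappa|$ on the face
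$0$. Fix $\ell$ large and $L/r$ small. On the edges of this face we obtain
\[
|\nabla u|\le Cr^{-3}\sum_{B(0,r)}|u|+\tfrac1{100}\sup_{B(0,r/2)}|\nabla u| .
\]
For bounded $r\ge1$ this is trivial. Apply it at each $x$ with the radius
$r_x=r-d(x,0)$, multiply by $r_x^3$ and take the maximum over $x$. The last term
is absorbed.
\end{proof}

\subsection{Positive responses}
We return to a convergent sequence of pinned models, with holes. A \textbf{bulk
hexagon} $B$ is a rescaled lattice ball whose concentric dilate $4B$ has closure
in $\cL$. We write $NB$ for the corresponding set of faces.

\begin{Prop}\label{p:resp}
Let $B$ be a bulk hexagon, and let $u\ge0$ be one of the following.

\textup{(a)} $u=\Cov(X,h(\cdot))$, where $X$ is an increasing function of the
heights outside $NB$ and $|X-\EE X|\le N^5$.

\textup{(b)} The difference of the mean heights in two convergent sequences with
the same $V$, $M_0$ and $\rho$, and with ordered pinned values.

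Put $\bar u=N^{-2}\sum_{NB}u+N^{-1}$. Then, uniformly in $X$,
\[
N|\nabla u|\le C\bar u\ \text{ on }\tfrac14NB,\qquad
\langle u,\Delta\varphi\rangle=o(\bar u)\ \text{ for }\varphi\in
C_c^\infty(\tfrac18B).
\]
\end{Prop}

\begin{proof}
In case (a), reweighting by $1+(X-\EE X)/(2N^5)$ gives a stochastically larger
measure. In both cases $u$ is therefore a multiple, at most polynomial in $N$, of
$\EE(m_{\gamma'}-m_\gamma)$. Here $\gamma\le\gamma'$ are coupled configurations,
and $m_\gamma$ is the mean height in $NB$ given $\gamma$ outside. Outcomes which
are not typical contribute less than any power of $N$.

On $2NB$ we can pass from $\gamma$ to $\gamma'$ by raising one face at a time.
Indeed, among the faces where the two differ, one with the smallest absolute
height can be raised. A step changes $m_\gamma$ only if the raised face $x$ is
outside $NB$ and adjacent to it. In that case consider the simple model with
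free faces $NB\cup\{x\}$. There $h(x)=\pm1_e+\text{const}$ for an outer edge $e$
of $x$, so the change of $m_\gamma$ is a multiple of $u_e$. This change is
nonnegative.

The mean height of this simple model lies between $m_\gamma$ and $m_{\gamma'}$.
By Fact~\ref{f:local} its local slope converges to $\rho$ on $\frac12NB$,
uniformly over all such models. The first estimate holds for each step by
Proposition~\ref{p:grad}. The second follows from \eqref{e:weak} with
$\alpha=2\Re z$, $\beta=|z|^2$ and the test function $\varphi/\Im z$, by
\eqref{e:P}. Since all the steps are nonnegative, both estimates can be summed.
\end{proof}

Thus functions of this kind with bounded $\bar u$ are precompact for locally
uniform convergence, and their limits are harmonic.

\section{The bi-local term at the boundary}\label{s:boundary}

\begin{Prop}\label{p:bdry}
Consider a convergent sequence of simple models. If the edges $e_N$ and the
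faces $y_N$ satisfy $e_N/N\to x_0\in\cL$ and $y_N/N\to y_0\notin\cL$, then
$Nu_{e_N}(y_N)\to0$.
\end{Prop}

The proof occupies this section. Put $u=\pm Nu_{e_N}$, and rescale $\tilde u$
and $\kappa$ by the same factor. Fix $\theta>0$. We show that $u(y_N)\le4\theta$
for large $N$.

\subsection{Where $u$ is large the tiling is liquid}
Let $B$ be a bulk hexagon centered at $x_0$. The number $u_e(y)$ is the
increment of $\Gamma(\cdot,y)$ across $e$. Proposition~\ref{p:resp}(a) with
$X=h(y)$ and Lemma~\ref{l:simple} give
\begin{equation}\label{e:uU}
|u(y)|\le C\big(U(y)+N^{-1}\big)\le C'\qquad\text{for all }y\notin NB .
\end{equation}
Let $\cW=\{u>\theta\}\cup3NB$. By \eqref{e:uU}, Lemma~\ref{l:simple} and
Fact~\ref{f:local}, all edges of $\cW$ have positive probability. For the same
reasons there is $\epsilon>0$, independent of $r$ and of large $N$, such that
$B(y,r)$ is $\epsilon$-liquid whenever $B(y,r+1)\subset\cW$. Let
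\[
\cG=\{y:B(y,r+1)\subset\cW\}.
\]

Let $f,\tilde f$ be the convolutions of $u,\tilde u$ with an even mollifier
supported in $B(0,\ell)$. By Lemma~\ref{l:linear}, deep inside $\cW$ and away
from $e_N$,
\[
df=\Re(\kappa\,d\zeta)+O(|\kappa|/\ell),\qquad
d\tilde f=\Re(z\kappa\,d\zeta)+O(|\kappa|/\ell).
\]
We fix $\ell$ large, and then $r$ much larger. Outside $NB$, and within distance
$2\ell$ of $\cG$, we then have
\begin{equation}\label{e:qr}
df\wedge d\tilde f\ge c|df|^2,\qquad |d\tilde f|\le C|df|
\end{equation}
for a fixed orientation of the plane. Lemma~\ref{l:linear} also gives the
following property.

\smallskip
\noindent$(*)$ Within distance $\ell$ of each $y\in\cG\setminus2NB$ there is a
unit disk on which $f\ge u(y)+|\kappa(y)|$ and $|df|\ge c|\kappa(y)|$.
\smallskip

Suppose that $t\ge0$ and $u\le t$ outside $\cG$. Then $(f-t)_+$ is supported
within distance $2\ell$ of $\cG$. Since $d\tilde f$ is closed, the integral of
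$d(\chi^2(f-t)_+)\wedge d\tilde f$ vanishes for every cutoff $\chi$ which is
zero near $NB$. With \eqref{e:qr} and \eqref{e:uU} this gives
\begin{equation}\label{e:cacc}
\int\chi^2|d(f-t)_+|^2\le C\int|d\chi|^2 .
\end{equation}

\subsection{There is no jump at the scale of the lattice}
Let $t_*$ be the maximum of $u$ over the faces of $\cG$ adjacent to its
complement, attained at $y_*$. By Lemma~\ref{l:max}, $u\le\max(t_*,0)$ outside
$\cG$. We claim that $t_*<2\theta$ for large $N$.

Suppose not. Some face at distance $r+2$ from $y_*$ has $u\le\theta$. By
Lemma~\ref{l:edge}, applied to $F^\bullet$ and $F^\circ$, we have
$|\nabla u|\le C|\kappa(y_*)|$ on all edges of $B(y_*,r+1)$. Hence
$|\kappa(y_*)|\ge c\theta$, with $c$ independent of $N$.

Apply \eqref{e:cacc} with $t=t_*$ and a logarithmic cutoff around $y_*$ between
the radii $2\ell$ and $cN$. The right side is $O(1/\log N)$, while the left side
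is bounded below by $(*)$. This proves the claim.

\subsection{End of the proof}
We now know that $u\le2\theta$ outside $\cG$. So $(f-2\theta)_+$ vanishes near
the complement of $\cW$, and by \eqref{e:cacc} it has bounded energy outside
$2NB$.

Suppose that $u(y_N)>4\theta$ along a subsequence. Then $y_N\in\cG$, and by
$(*)$ we have $f>3\theta$ at a point within distance $\ell$ of $y_N$. The
component of $\{f>3\theta\}$ containing this point reaches $NB$. Otherwise the
integral of $df\wedge d\tilde f$ over it would vanish, contrary to \eqref{e:qr}.

On the other hand, a face outside $\cW$ lies at distance $o(N)$ from $y_N$.
Otherwise a macroscopic ball around $y_N$ would be $\epsilon$-liquid along a
subsequence, and $y_0$ would belong to $\cL$. By Lemma~\ref{l:max} this face is
joined within $\{u\le\theta\}$ to $e_N$ or to infinity.

So $(f-2\theta)_+$ oscillates by at least $\theta$ on every circle around $y_N$
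with radius between $o(N)$ and $cN$. Its energy tends to infinity, a
contradiction. This proves Proposition~\ref{p:bdry}.

\section{The scaling limit with pinned holes}\label{s:scaling}

\subsection{The covariance}

\begin{Prop}\label{p:cov}
Along a convergent sequence of pinned models, $\Gamma(N\cdot,N\cdot)\to G/\pi$
locally uniformly off the diagonal of $\cL^2$ and in
$L^1_{\mathrm{loc}}(\cL^2)$. Moreover $U(N\cdot)$ converges locally uniformly to
$U_0(y)=\frac1\pi\int G(x,y)\,dx$.
\end{Prop}

\begin{proof}
\emph{Compactness.} We have $U\le C$ by Lemma~\ref{l:cut}. By
Proposition~\ref{p:resp}, along a subsequence $\Gamma$ converges locally
uniformly off the diagonal to a function $\Gamma_\infty\ge0$, harmonic in each
variable. By \eqref{e:Umu} and \eqref{e:mu}, a strip of width $\eta N$
contributes $O(\eta)$ to $U(y)$. So no mass concentrates on the diagonal.

Split $U(y)$ into the contributions of the faces $x$ inside and outside a bulk
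hexagon around $y$. The second is a positive response. Hence $U$ has a locally
uniform subsequential limit $U_\infty$. By B\^ocher's theorem
$\Delta\Gamma_\infty(\cdot,y)=c(y)\delta_y$ with $c$ continuous, and the same
splitting gives $\Delta U_\infty=c$.

\emph{The constant.} Use the equality in \eqref{e:ward} with $\phi=4-(s/N)^2$.
Consider a term of \eqref{e:defect} which involves a face of a bulk hexagon. It
vanishes unless the row has at most one dimer of type 3 between $x_k$ and an end
of its segment. By Fact~\ref{f:conc} this has exponentially small probability.
The other terms are increasing, so the covariance in \eqref{e:ward} has a
harmonic limit by Proposition~\ref{p:resp}(a). By \eqref{e:mu} and
\eqref{e:ridge} we get $c=\Delta U_\infty=1/\pi$.

It follows that $\Gamma_\infty\ge G/\pi$ and that $U_\infty-U_0$ is nonnegative
and harmonic. Since $\int\Gamma_\infty(x,y)\,dx\le U_\infty(y)$, it only remains
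to prove that $U_\infty=U_0$.

\emph{Simple models.} Let $\cL_1$ be a component of $\cL$ and $y,y'\in\cL_1$.
Sum Proposition~\ref{p:bdry} along a path from $Ny$ to $Ny'$. We find that
$\Gamma(x,Ny)-\Gamma(x,Ny')$ is uniformly small when $x/N$ is outside a large
compact subset of $\cL$. By the maximum principle its limit is
$(G(\cdot,y)-G(\cdot,y'))/\pi$. Along a further subsequence, therefore,
\[
N^{-2}\sum_x\Gamma(x,Ny)\,\delta_{x/N}\longrightarrow
\frac1\pi G(x,y)\,dx+\nu,
\]
where the measure $\nu\ge0$ on the plane does not depend on $y\in\cL_1$.

Suppose $\nu\ne0$. Then $U_\infty$ is bounded below on $\cL_1$. By
Lemma~\ref{l:simple} so are the $\rho_j$, and $\Im z$ is bounded. Let $s_-<s_+$
be the infimum and supremum of $s$ on $\cL_1$. By \eqref{e:ridge},
\[
U_0\le\frac1{2\pi}(s-s_-)(s_+-s)\Im z .
\]
Write $4-s^2=\phi_++\phi_-$ with smooth $\phi_\pm\ge0$ on $[-2,2]$ and
$\phi_\pm(s_\pm)=0$. Pass to the limit in \eqref{e:ward}, and then let
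$s(y)\to s_\pm$. We get $-\int\phi_\pm''\,d\nu\le0$. The sum of these two
inequalities gives $\nu=0$.

\emph{Models with holes.} Apply the result just proved to the typical simple
models of Lemma~\ref{l:cut}. Their liquid regions are contained in $\cL$, so
$U_\infty\le CU_0$. A Green potential has no positive harmonic minorant. Hence
$U_\infty=U_0$.
\end{proof}

\subsection{Derivation of Proposition~\ref{p:pinned}}
Write $\xi(\varphi)=\langle h-\EE h,\varphi\rangle$ and fix $\xi=\xi(\varphi)$.
We show that for every $f\in C_c^\infty(\cL)$ and real $t$
\begin{equation}\label{e:SD}
\EE\big[\xi(\Delta f)e^{it\xi}\big]
-\frac{it}\pi\langle f,\varphi\rangle\,\EE e^{it\xi}\longrightarrow0 .
\end{equation}
Split $f$ into $O(\eta^{-2})$ bounded pieces $f_k$ with $\cE(f_k)\le C$, each
supported inside a bulk hexagon $B_k$ of radius $\eta$. Let $\cF$ be generated
by the heights outside $NB_k$. Put $X=\xi(\Delta f_k)$ and
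$Y=\xi-\EE[\xi\mid\cF]$.

Apply Proposition~\ref{p:cov} to the model and to its conditioned versions. By
Lemma~\ref{l:simple}, the conditional covariances are bounded, and a thin layer
along the boundary of $B_k$ contributes little to them. Both $\Var X$ and
$\EE\Var(X\mid\cF)$ tend to $\cE(f_k)/\pi$. So $\EE[X\mid\cF]\to0$ in $L^2$.
Likewise $\EE[XY\mid\cF]\to\langle f_k,\varphi\rangle/\pi$ in $L^1$. Finally
$\EE Y^4\le C\eta^8$ by Lemma~\ref{l:simple}(b). Expanding $e^{itY}$ to first
order gives
\[
\EE[Xe^{it\xi}]=\frac{it}\pi\langle f_k,\varphi\rangle\,\EE e^{it\xi}
+O(\eta^4)+o(1).
\]
Sum over $k$, let $N\to\infty$ and then $\eta\to0$. This proves \eqref{e:SD}.

The variance of $\xi(\Delta f)-\xi$ tends to $\cE(f-G\varphi)/\pi$, which can be
made arbitrarily small. So the characteristic function $\Phi$ of any limit of
$\xi$ satisfies $\Phi'(t)=-t\pi^{-1}\langle\varphi,G\varphi\rangle\Phi(t)$. The
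limit is Gaussian with the required variance.\qed

\section{Lifting the holes}\label{s:lift}

\subsection{The setup and the result}

\begin{Def}
A \textbf{separation} of a convergent sequence of pinned models consists of
\begin{enumerate}
\item a union $\Sigma$ of finitely many components of $\cL$, each conformally
equivalent to a domain bounded by finitely many disjoint circles;
\item a partition of the complement of $\Sigma$ in the sphere into two compact
sets $S^+$ and $S^-$, both of which meet the complement of $\Omega$.
\end{enumerate}
\end{Def}

The circles fall into two families $\partial^+$ and $\partial^-$, according to
the set which they face. For large $N$ the pinned faces fall likewise into two
sets $Y^+$ and $Y^-$. Let $H$ be harmonic on $\Sigma$, equal to $1$ on
$\partial^+$ and to $0$ on $\partial^-$, and put $\cE_0=\cE(H)$. Let $\PP_k$ be
the model in which $Y^+$ is raised by $k$, and $Z_k$ its number of
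configurations.

\begin{Prop}\label{p:lift}
For every separation,
\[
q:=\frac{Z_1Z_{-1}}{Z_0^2}\longrightarrow e^{-\pi\cE_0}.
\]
Moreover $\EE_1h-\EE_0h$ and $\EE_0h-\EE_{-1}h$ converge to $H$, locally
uniformly on $\Sigma$.
\end{Prop}

The proof uses Sheffield's cluster swapping \cite{She}. The Gaussian computation
is modeled on those of Lupu and Werner \cite{LW} and of Aru, Lupu and
Sep\'ulveda \cite{ALS} for first passage sets of the free field. At the outset
we know nothing about the boundary values of mean heights. We therefore prove
first a lower bound on $q$, which does not need them. This bound determines the
boundary values, and they give the upper bound.

\subsection{Reflecting two tilings}
Let $(h,h')$ have law $\QQ_0=\PP_0\otimes\PP_0$ or
$\QQ_2=\PP_1\otimes\PP_{-1}$, and put $D=h-h'$. Then $D=0$ on $Y^-$, while on
$Y^+$ it equals $0$ or $2$ respectively. It changes by at most $1$ between
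adjacent faces. Let $\mathcal C$ be the union of the components of $\{D\le0\}$
which meet $Y^-$. On the faces outside $\mathcal C$ and adjacent to it, $D=1$.

Outside $\mathcal C$, replace $(h,h')$ by $(h'+1,h-1)$. This changes $D$ into
$2-D$ there, and changes nothing on $\mathcal C$ and its neighbors. It is a
bijection between the pairs of $\QQ_2$ and the pairs of $\QQ_0$ for which
$\mathcal C$ avoids $Y^+$. In particular $q\le1$.

For small $\eta$, let $O$ be the union of $S^+$ and of the open collars of width
$\eta$ along the circles $\partial^+$. We explore $\mathcal C$ from $Y^-$. At
each step we reveal $(h,h')$ at a new face adjacent to an explored face with
$D\le0$. We stop if a revealed face lies in $NO$, or else when no such step is
possible. Call the second case $E$. The reflection preserves the exploration, so
\begin{equation}\label{e:qE}
\QQ_0(E)=q\,\QQ_2(E).
\end{equation}

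Let $A$ be the explored set, including $Y^-$. Given the exploration, $h$ and
$h'$ are independent pinned models, with no new holes. Let $\mm$ be the
conditional mean of $D$. Since $D\le1$ on $A$, Fact~\ref{f:mono} gives
$\mm\le1$ under $\QQ_0$ and $\mm\le2$ under $\QQ_2$.

\subsection{The limit of the exploration}
The measure $N^{-2}\sum_{x\in V}(2-\mm(x))\delta_{x/N}$ is nonnegative and has
bounded expected mass. Pass to a subsequence and use Skorokhod's representation.
We may then assume that almost surely the outcomes are eventually typical, and
that this measure, $N^{-1}A$ and $1_E$ converge. We keep the names $A$, $E$,
$\mm$ for the limits. By Proposition~\ref{p:resp}(b), $\mm$ converges locally
uniformly on $\Sigma\setminus A$ to a harmonic function.

Let $\Sigma_A$ be the union of the components of $\Sigma\setminus A$ which
contain a collar. Every component of $A$ meets $S^-$. So the components of
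$\Sigma_A$ are finitely connected and have no punctures. Thus $\Sigma_A$ and
$S^+$ define a separation of the conditioned models. Let $H_A$ and $\cE_A$ be
the corresponding harmonic function and energy.

On $E^c$, the set $A$ contains a continuum which crosses a collar of fixed width
and ends at distance $\eta$ from its circle. Around this endpoint, $H_A$ takes
both values $0$ and $1$ on each circle of radius between $2\eta$ and a constant.
Hence
\begin{equation}\label{e:Theta}
\cE_A\ge\Theta:=\frac1{2\pi}\log\frac c\eta\qquad\text{on }E^c .
\end{equation}

By Proposition~\ref{p:pinned}, every test function $\omega$ in the collars
satisfies
\begin{equation}\label{e:var}
\EE\langle\mm-\EE D,\omega\rangle^2\le\frac2\pi\langle\omega,G\omega\rangle .
\end{equation}
Take for $\omega$ a rotation invariant probability density at distance about $t$
from a circle of $\partial^+$, multiplied by a fixed trigonometric function of
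the angle. The right side of \eqref{e:var} tends to $0$ with $t$. Under $\QQ_0$
we have $\EE D=0$. So almost surely each Fourier coefficient of the harmonic
function $\mm$ vanishes at the circle. Therefore $\mm$ extends across
$\partial^+$ by odd reflection, and $\mm=0$ on $\partial^+$.

\subsection{The lower bound}
Let $\chi$ be smooth, supported in $O$ and equal to $1$ near $S^+$. If $f$ is
harmonic in the collars, $\langle f,\Delta\chi\rangle$ is its outward flux
through $\partial^+$. Thus $\langle H_A,\Delta\chi\rangle=\cE_A$. Also
$G\Delta\chi=\chi-H$, so that
$\langle\Delta\chi,G\Delta\chi\rangle=\cE(\chi)-\cE_0$.

Work under $\QQ_0$, and put $W=-\langle\mm,\Delta\chi\rangle$. The function
$1-H_A-\mm$ vanishes on $\partial^+$. Since $\mm\le1$, it is nonnegative on
$\Sigma_A$ by the maximum principle. Its outward flux through $\partial^+$ is
therefore at most zero:
\begin{equation}\label{e:W}
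W\le\cE_A .
\end{equation}

By Proposition~\ref{p:pinned}, the limit of $-\langle D,\Delta\chi\rangle$ is a
centered Gaussian of variance $\frac2\pi(\cE(\chi)-\cE_0)$. Given the
exploration, it is a Gaussian of mean $W$ and variance
$\frac2\pi(\cE(\chi)-\cE_A)$. Comparing the Laplace transforms of these limit
laws, we get
\begin{equation}\label{e:laplace}
\EE\exp\big(tW-t^2\cE_A/\pi\big)=\exp\big(-t^2\cE_0/\pi\big),
\qquad t\in\mathbb R .
\end{equation}
On $E^c$, \eqref{e:W} and \eqref{e:Theta} give
$\pi(W-\cE_A)\le\frac\pi2W-\frac\pi4\cE_A-\frac\pi4\Theta$. Use
\eqref{e:laplace} with $t=\pi$ and with $t=\pi/2$. We find
\begin{equation}\label{e:sandwich}
e^{-\pi\cE_0}-e^{-\pi\Theta/4}\le\EE\big[e^{\pi(W-\cE_A)};E\big]
\le e^{-\pi\cE_0}.
\end{equation}
By \eqref{e:W}, $\liminf\QQ_0(E)$ is at least the left side. Since
$q\ge\QQ_0(E)$, letting $\eta\to0$ gives $\liminf q\ge e^{-\pi\cE_0}$. In
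particular $Z_{\pm1}>0$ for large $N$.

\subsection{The mean heights}
Fix $\eta$ so that $\QQ_0(E)$ stays bounded below. The functions
$d^+=\EE_1h-\EE_0h$ and $d^-=\EE_0h-\EE_{-1}h$ take values in $[0,1]$. They have
harmonic subsequential limits by Proposition~\ref{p:resp}(b). Their sum is the
mean of $D$ under $\QQ_2$. On $E$, the reflection changes $\mm$ into $2-\mm$ in
the collars. Hence, for a test function $\omega$ there,
\[
\QQ_0(E)\,\langle2-d^+-d^-,\omega\rangle^2
\le2\Var_{\QQ_0}\langle D,\omega\rangle+2q\Var_{\QQ_2}\langle D,\omega\rangle .
\]
In the limit the right side is at most $\frac8\pi\langle\omega,G\omega\rangle$.
Let $\omega$ be a rotation invariant probability density which approaches a
circle of $\partial^+$. We see that the nonnegative harmonic functions
$1-d^\pm$ have averages tending to zero at this circle. So $d^\pm=1$ on
$\partial^+$.

Raising $Y^+$ is the same as lowering $Y^-$, up to a global constant. Exchanging
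the roles of the two sides, we find $d^\pm=0$ on $\partial^-$. Hence $d^\pm=H$.
This proves the second claim of Proposition~\ref{p:lift}, for every separation.

\subsection{The upper bound}
We apply this claim to the conditioned models and to $\Sigma_A$.

Under $\QQ_0$, on $E$, we have $h=h'+1$ on all explored faces adjacent to
unexplored ones, and $h=h'$ on $Y^+$. So $\mm=1-H_A$ on $\Sigma_A$, and
$W=\cE_A$. Now \eqref{e:sandwich} gives $\limsup\QQ_0(E)\le e^{-\pi\cE_0}$.

Under $\QQ_2$ we have $h\le h'+1$ on $A$ and $h=h'+2$ on $Y^+$. So
$\mm\le1+H_A$ on $\Sigma_A$. Since $\EE D\to2H$, the argument after
\eqref{e:var} gives $\mm=2$ on $\partial^+$. Comparing fluxes, we get
$\langle\mm,\Delta\chi\rangle\ge\cE_A$. The left side has mean $2\cE_0$, because
it is bounded in $L^2$ before the limit. By \eqref{e:Theta} and Markov's
inequality, $\limsup\QQ_2(E^c)\le2\cE_0/\Theta$.

Insert both bounds into \eqref{e:qE} and let $\eta\to0$. This gives
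$\limsup q\le e^{-\pi\cE_0}$ and completes the proof of
Proposition~\ref{p:lift}.\qed

\subsection{Derivation of Theorem~\ref{t:main}}
The surface $\Sigma$ has no puncture. At a puncture, the holomorphic function
$z$ would extend with a value in the upper half plane. The complex structure
would then be quasiconformally equivalent to the Euclidean one near this end,
and $S_j$ would be a point. So $\Sigma$ is conformally a circle domain, and
$Q(k)=\cE(\sum_jk_jH_j)$ is a positive definite quadratic form on $\mathbb R^g$.

Let $n^*$ maximize $Z$. By Fact~\ref{f:conc}, $\EE|n-n^*|=o(N)$. So for each
fixed $k$ the model pinned at $n^*+k$, if it is not empty, is convergent with
the same $\rho$. Apply Proposition~\ref{p:lift} to it with
$S^+=\bigcup_{j\in J}S_j$, for each nonempty $J\subset\{1,\dots,g\}$. By
induction on $|k|$, $Z(n^*+k)>0$ for large $N$. Moreover the function
\[
f_N(k)=\log Z(n^*+k)-\log Z(n^*)+\frac\pi2Q(k)
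\]
has second differences tending to zero in every direction $1_J$, at every fixed
$k$.

Let $\delta_i$ be the difference operator in $k_i$. The one in the direction
$1_{\{i,j\}}$ is $\delta_i+\delta_j+\delta_i\delta_j$. Its square equals
$2\delta_i\delta_j$ modulo multiples of $\delta_i^2$ and $\delta_j^2$. So the
mixed differences tend to zero as well, and
\begin{equation}\label{e:quad}
\log\frac{Z(n^*+k)}{Z(n^*)}=-\frac\pi2Q(k)+v_N\cdot k+o(1)
\end{equation}
for each fixed $k$. The vectors $v_N$ are bounded because $n^*$ is a maximum.

It remains to bound the tails. Add a coordinate $k_0$ for the exterior, so that
$Z$ becomes invariant under constant shifts. Let $I(k)\ge0$ be minus the left
side of \eqref{e:quad}. Finite subsets of a distributive lattice satisfy
Daykin's inequality $|\mathcal A||\mathcal B|\le
|\mathcal A\wedge\mathcal B||\mathcal A\vee\mathcal B|$ \cite{Day}. Applied to
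the height functions with boundary values $n^*+k$ and $n^*+(a,\dots,a)$, it
gives
\[
I(k)\ge I(k\wedge a)+I(k\vee a),\qquad a\in\mathbb Z .
\]
By \eqref{e:quad} there is an integer $L$ such that, for large $N$, $I(k)\ge1$
whenever $\max k-\min k=L$. Cutting $k$ into layers of thickness $L$ gives
$I(k)\ge\lfloor(\max k-\min k)/L\rfloor$ for all $k$. So $n-n^*$ has uniformly
exponential tails. Completing the square in \eqref{e:quad} proves (i).

For each fixed $k$, given $n=n^*+k$, the field $h-\EE[h\mid n]$ converges to the
GFF by Proposition~\ref{p:pinned}. By Proposition~\ref{p:lift},
$\EE[h\mid n^*+k]-\EE[h\mid n^*]\to\sum_jk_jH_j$. This difference is bounded by
$\max|k_j|$, so it can be averaged over $k$. This proves (ii).\qed

\section{Discussion and perspectives}\label{s:disc}

\subsection{Relations with the exactly solvable cases}
In \cite{BGG,Nic,CD} the discrete Gaussian is extracted from an asymptotic
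expansion of the partition function, or from the limit of $K^{-1}$. We never
compute this limit. Section~\ref{s:lift} uses only monotonicity, the reflection,
Proposition~\ref{p:resp}, and Proposition~\ref{p:pinned} for the rough domains
left by an exploration. This is why rough boundaries enter our argument even
when the original domain is a polygon.

\subsection{Open questions and possible extensions}\

\smallskip
\noindent\textbf{1:} We do not determine $c_N$ modulo $\mathbb Z^g$. It depends
on the microscopic form of the boundary.

\smallskip
\noindent\textbf{2:} Theorem~\ref{t:main} says nothing about the relative height
of two holes which the liquid region does not separate.

\smallskip
\noindent\textbf{3:} Lemma~\ref{l:row} is special to lozenges. One may ask what
replaces it on other periodic graphs with holes.

\appendix

\section{Proof of Lemma~\ref{l:entries}}\label{a:entries}

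We use induction on the distance between $b$ and $w$. For an edge, the entry is
a probability and Fact~\ref{f:local} applies. Otherwise let
$w=w_0,b_0,w_1,\dots,w_k,b_k=b$ be a geodesic of the honeycomb lattice. Write
\eqref{e:det} for the edges $w_ib_i$. The left side converges. All entries other
than $K^{-1}(b,w)$ converge by induction. The cofactor of this entry is
$\pm\PP(b_0w_1,\dots,b_{k-1}w_k\in M)$. So it suffices to check that this
pattern has positive probability under $\PP_\rho$.

Along a geodesic, the steps from white to black and those from black to white
use disjoint sets of types. The edges $b_iw_{i+1}$ are therefore all parallel,
or else form a monotone path of lozenges. In both cases they extend to a tiling
of the plane. Since $\rho$ is in the interior of the set of slopes, a finite
piece of this tiling can be joined, by Lipschitz extension of heights, to
typical boundary values of $\PP_\rho$ on a large ball. The Gibbs property gives
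positivity.\qed

\section{Proof of Lemma~\ref{l:edge}}\label{a:edge}

By continuity it suffices to treat generic weights close to $1$. By
Lemma~\ref{l:sign} we may assume that $F$ has no zero on $B(y,r+1)$. The black
vertices of $B(y,k)$ form a hexagon $\mathsf Q_k$ in the triangular lattice of
black vertices. Its triangles correspond alternately to white vertices and to
faces. Call an edge of this lattice \emph{flat} if $F$ has the same sign at its
two ends. By $KF=0$ and Lemma~\ref{l:sign}, every triangle of $\mathsf Q_{r+1}$
has exactly one flat side.

Proposition~\ref{p:wave} gives the required bound on $\mathsf Q_{r-r_0}$, for a
constant $r_0=r_0(\epsilon)$. Along a side of this hexagon, $(-1)^mF(b_m)$ is
locally a positive multiple of $\cos(\pi\rho_jm+\text{const})$, up to a small
error relative to the amplitude. So each window of a certain bounded length
contains a flat edge. For large $r$, every side has at least $r_0+2$ flat edges.

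We pass from $\mathsf Q_k$ to $\mathsf Q_{k+1}$ by adding one row along each of
the six sides in turn. Suppose a side has $m$ edges, $f$ of them flat. The new
row has $m-1$ edges, $f'$ of them flat. Each triangle based on a nonflat edge of
the new row shares its flat side with a triangle based on a nonflat edge of the
old row, and this map is injective. So $f'\ge f-1$. Every row added up to
$\mathsf Q_{r+1}$ therefore contains a flat edge.

If the triangles based on the old row are the white vertices, $KF=0$ expresses
each new value through two old ones. Otherwise it bounds a positive combination
of any two consecutive new values by an old one. At a flat edge this bounds both
values, and the bound then propagates along the row. The number of steps depends
only on $\epsilon$ and $r$.\qed

\end{document}
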